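\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{MainThm}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Affine Manifolds of Rank Greater Than Half the Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
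We classify the affine manifolds of rank $r$ in genus $2r-1$ for every $r\ge 2$. The case $r=2$ is the theorem of Aulicino and Nguyen, and the general statement is the Almost High Rank Conjecture of Apisa and Wright. Together with the high rank theorem of Apisa and Wright, this determines every orbit closure of translation surfaces whose rank exceeds half the genus.
\end{abstract}

\tableofcontents

\section{Introduction}

A holomorphic $1$-form $\omega$ makes a compact Riemann surface $X$ into a translation surface. The group $\GL$ acts on the strata of such surfaces. By \cite{EM,EMM,Fi2}, its orbit closures are algebraic varieties which are linear in period coordinates. They are called \emph{affine manifolds}, or invariant subvarieties. McMullen classified them in genus two \cite{Mc}. In higher genus the classification has been organized by the \emph{rank} \cite{Wr15}, an integer between $1$ and the genus $g$ which equals half the number of independent absolute periods.

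In this paper we settle the case of rank $(g+1)/2$. With \cite[Thm. 1.1]{AW23}, which covers rank at least $g/2+1$, we obtain the following.

\begin{MainThm}\label{thm:A}
An affine manifold of genus $g$ surfaces with rank greater than $g/2$ is one of the following: a component of a stratum, the locus of holonomy double covers of a component of a stratum of quadratic differentials, or a component of the locus of unramified double covers of a component of a stratum or of a hyperelliptic locus.
\end{MainThm}

In particular, all affine manifolds of rank at least three in genus at most five are now known. The inequality must be strict: the Gothic locus \cite{MMW} has rank two in genus four and is not on the list.

Rank two in genus three was classified in the series \cite{NW,ANW,AN16,AN20}, which ends with the paper of Aulicino and Nguyen that we generalize here. Apisa later found a shorter proof \cite{Ap24}. In arbitrary genus, Mirzakhani and Wright treated full rank \cite{MW18}, and Apisa treated the hyperelliptic components \cite{Ap18}. The closest earlier work is that of Apisa and Wright \cite{AW23}. Besides rank at least $g/2+1$, they handled rank $(g+1)/2$ in the minimal strata, and they stated the general case as the \emph{Almost High Rank Conjecture}. More recent results concern rank two in $\mathcal H(6)$ \cite{SY} and inequalities between rank and rel \cite{Ya}.

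Aulicino and Nguyen find an involution on a degenerate surface and extend it across the collapsed cylinders. Apisa and Wright show instead that all cylinders are free or come in twins. In rank $(g+1)/2$ the latter is false, since cylinders can come in fours. Also, a degeneration might create marked points that the involution does not preserve. We avoid both difficulties by working in cohomology. An affine manifold determines a rational reflection of $H^1(X)$, and by the Torelli theorem an involution of $X$ exists as soon as this reflection preserves the integer lattice. Integrality is a discrete condition which ignores marked points, and it can be checked on different sublattices with different degenerations.

The degenerations themselves owe much to \cite{AW23}. Our contractions are versions of the double degenerations developed there jointly with Mirzakhani. The idea of carrying a collection of cylinders to the boundary as a certificate comes from the same paper, and Proposition~\ref{prop:prime} is a variant of \cite[Prop. 2.6]{AW23}. Our comparison of the heights lost by parallel cylinders is an averaged form of the overcollapsing arguments used in \cite{AW23,Ap24}. The genus three classification and the high rank theorem are inputs to our proof, and are not reproved.

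\subsection{Statement of the Main Result}

\begin{theorem}\label{thm:main}
Let $\cM$ be an affine manifold of rank $r\ge2$ in genus $g=2r-1$, without marked points. Then one of the following holds.
\begin{itemize}
\item[(a)] $\cM$ is the locus of holonomy double covers of a component of a stratum of quadratic differentials of genus $r-1$ with exactly four singularities of odd order.
\item[(b)] $\cM$ is a component of the locus of unramified double covers of the surfaces in $\cN$, where $\cN$ is a component of a stratum or a hyperelliptic locus in genus $r$.
\end{itemize}
\end{theorem}

For $r=2$ this is \cite[Thm. 1.1]{AN20}. Let $\Sigma$ be the set of zeros of $(X,\omega)\in\cM$, let $T\subset H^1(X,\Sigma;\bC)$ be the tangent space to $\cM$, and let $p$ be the projection to $H^1(X;\bC)$. The subspace $p(T)$ is symplectic \cite{AEM}. Let $s$ be the linear map equal to $1$ on $p(T)$ and to $-1$ on its symplectic complement. We call $\cM$ \emph{integral} if $s$ preserves $H^1(X;\Z)$. We will see that Theorem~\ref{thm:main} reduces to the following.

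\begin{theorem}\label{thm:int}
Every affine manifold of rank greater than $g/2$ is integral.
\end{theorem}

\subsection{Outline}

Section~\ref{sec:prelim} states the results we use and sets up two kinds of degeneration. In Section~\ref{sec:int} we prove Theorem~\ref{thm:main} for integral affine manifolds. The rest of the paper proves Theorem~\ref{thm:int} by induction on the dimension. Section~\ref{sec:rel} treats affine manifolds with rel. For those without rel, Section~\ref{sec:prime} produces a suitable degeneration, and Section~\ref{sec:norel} analyzes its two possible topological types. Two constructions of quadratic differentials are postponed to the appendices.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Affine Manifolds}: We often write $X$ for $(X,\omega)$. Marked points, when present, belong to $\Sigma$. We always work on one branch of $\cM$, and we transport $T$ and homology classes along paths by the flat connection. Elements of $H_1(X,\Sigma)$ are regarded as functionals on $T$. The intersection form pulls back to a form $\langle\,,\rangle$ on $T$. Its radical is $T\cap\ker p$, the space of \emph{rel vectors}.

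If the rank exceeds $g/2$, then $T$ is defined over $\Q$ \cite{Wr14}. All affine manifolds below are defined over $\Q$, so square-tiled surfaces are dense in them. We call $X$ \emph{generic} if any two classes in $H_1(X,\Sigma;\Q)$ whose periods are linearly dependent over $\R$ are linearly dependent on $T$. Almost every surface is generic.

\begin{theorem}[\cite{Fi1,Fi2}; see also {\cite[Lem. 2.1]{Ya}}]\label{thm:filip}
The space $p(T)$ is a Hodge substructure of $H^1(X)$. If the absolute class of a holomorphic form lies in $p(T)$, then its relative class lies in $T$.
\end{theorem}

\noindent\textbf{The Form $B$}: For $x\in H_1(X)$, define $\xi_x\in p(T)$ by $\langle\xi_x,\xi\rangle=\xi(x)$ for all $\xi\in p(T)$, and put
$$B(x,y)=\langle\xi_x,\xi_y\rangle .$$
The class $2\xi_x$ is the image under $1+s$ of the Poincar\'e dual of $x$. Since the intersection form is unimodular, \emph{$\cM$ is integral if and only if $2B$ takes integer values on $H_1(X;\Z)$}. The number $B(x,y)$ depends only on $(T,\langle\,,\rangle)$ and on the functionals $x,y$. It is additive over orthogonal splittings of $T$.

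\medskip
\noindent\textbf{Cylinders}: A \emph{class} of cylinders is a maximal collection $\cC$ of cylinders whose core curves $c_i$ are proportional on $T$. Orient the $c_i$ consistently, let $c_i^*\in H^1(X,\Sigma)$ be their duals, and let $h_i$ be the heights. The Cylinder Deformation Theorem \cite[Thm. 5.1]{Wr15} says that
$$\tau_\cC=\textstyle\sum h_ic_i^*\in T.$$
A saddle connection crosses all the $c_i$ with the same sign, so $\tau_\cC$ vanishes on it only if it avoids the open cylinders of $\cC$.

A cylinder is \emph{free} if $c_i^*\in T$. An affine manifold is \emph{geminal} if every cylinder is free or has a twin, that is, a cylinder in its class which has the same height and circumference on all nearby surfaces and satisfies $c_i^*+c_j^*\in T$. We call a class \emph{exceptional} unless it consists of one cylinder, or of two with equal heights and circumferences. The next lemma is well known.

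\begin{lemma}\label{lm:rigid}
Suppose $\cM$ has no rel. Then every vector $\sum t_ic_i^*\in T$ supported on a class $\cC$ is a multiple of $\tau_\cC$. The heights in $\cC$ are commensurable. As long as these cylinders persist, they form a whole class and the ratios of their heights are constant. If there are no exceptional classes, then $\cM$ is geminal.
\end{lemma}
\begin{proof}
Pairing with such a vector is a multiple of the functional $c_1$. The form on $T$ is nondegenerate, so these vectors form a rational line. The rest follows because the $c_i^*$ are linearly independent.
\end{proof}

\noindent\textbf{The Boundary}: We use the partial compactification of \cite{MW17,CW}. A limit $Y$ is obtained topologically by pinching a subsurface of $X$ and separating and marking the resulting nodes. It may be disconnected. The relative cycles killed in this process are the \emph{vanishing cycles}. An affine manifold of possibly disconnected surfaces is \emph{prime} if it is not a product.

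\begin{theorem}[\cite{MW17,CW}, {\cite[Sect. 3]{AW23}}]\label{thm:bdry}
\begin{itemize}
\item[(a)] A limit $Y$ of surfaces in $\cM$ lies in an affine manifold $\cM_Y$ whose tangent space is the annihilator in $T$ of the vanishing cycles. This identification respects $\langle\,,\rangle$, and the radical consists of the vectors with no absolute periods on $Y$.
\item[(b)] $\cM_Y$ is a product of prime factors. In a prime affine manifold of rank $r'$, the absolute periods on any one component locally determine those on all the others, and the projection to each component is dense in an affine manifold of rank $r'$.
\end{itemize}
\end{theorem}

In particular, a prime affine manifold of rank $r'$ and total genus less than $2r'$ consists of connected surfaces.

\medskip
\noindent\textbf{Known Classifications}: A \emph{quadratic double} is the locus of holonomy double covers of a component of a stratum of quadratic differentials. It may have marked points which are fixed, or exchanged in pairs, by the holonomy involution $J$, with no other constraint. It is integral, because $s=-J^*$. A marked point is \emph{free} if it can be moved on its own.

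\begin{theorem}\label{thm:known}
Let $\cN$ be an affine manifold of connected genus $g$ surfaces.
\begin{itemize}
\item[(a)] \cite[Thm. 1.1]{MW18} If $\cN$ has rank $g$ and no marked points, it is a component of a stratum or a hyperelliptic locus, that is, a quadratic double of a genus zero stratum.
\item[(b)] \cite[Thms. 1.1 and 2.8]{AW23}, using \cite{Ap20,AW21}. If the rank is at least $g/2+1$, then after forgetting the free marked points, $\cN$ is a component of a stratum without marked points or a quadratic double.
\item[(c)] \cite{AW21} Suppose that $\cN$ has no rel and rank at least two, and that forgetting its marked points gives the quadratic double of a non-hyperelliptic component. Then all marked points are fixed by $J$.
\item[(d)] \cite[Thm. 1.1]{AW22} If $\cN$ is geminal of rank at least two and has no marked points, it is a component of a stratum or a quadratic double, or it consists of translation covers of surfaces of lower genus.
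\item[(e)] \cite[Thm. 7.2]{AW23} Suppose that $\cN$ has no rel and no marked points, and that some surface has two free cylinders, one contained in the closure of the other and crossing it once. Then $\cN$ is a component of a stratum or a quadratic double, and so is geminal.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lm:cover}
Let $\cM$ be as in Theorem~\ref{thm:main}. If a surface with dense orbit in $\cM$ is a translation cover of degree $d>1$, then $\cM$ is integral and satisfies Theorem~\ref{thm:main}(b).
\end{lemma}
\begin{proof}
The orbit closure $\cN$ of the base has rank $r$, so the base has genus at least $r$. Since $2g-2=2(2r-2)$, the Riemann--Hurwitz formula shows that the genus is $r$, that $d=2$, and that the cover is unramified. Theorem~\ref{thm:known}(a) applies to $\cN$, and $s$ is induced by the deck involution.
\end{proof}

\noindent\textbf{Collapsing Cylinders}: We need the following form of the cylinder degenerations of \cite[Sect. 4 and Lem. 9.1]{AW23}. Let $\cM$ have rank at least two and let $X$ be generic. Suppose that $\eta=\sum t_ic_i^*\in T$ is supported on parallel cylinders $C_i$, with $t_i\in\Q$ and some $t_i>0$. Let $\cC_0$ be the set of those $C_i$ for which $t_i/h_i$ is maximal. Let $a$ be a saddle connection joining the two sides of some $C_1\in\cC_0$, oriented so that $c_1^*(a)=1$. The path
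$$\omega-t\,\frac{\omega(a)}{t_1}\,\eta,\qquad 0\le t<1,$$
flattens the cylinders of $\cC_0$ in the direction of $a$. We call its limit the \emph{collapse}.

\begin{lemma}\label{lm:collapse}
The relative cycles in $\ol{\cC}_0$ span the same functionals on $T$ as $c_1$ and $a$. The collapse lies in a prime affine manifold with tangent space $\ker a$. Every saddle connection of $X$ parallel to $a$ lies in $\ol\cC_0$.
\end{lemma}
\begin{proof}
The first claim follows from genericity, since the heights in $\cC_0$ are commensurable. In particular $\ol\cC_0\neq X$, so the limit exists. Its vanishing cycles lie in $\ol\cC_0$ and include $a$.

Each component of the limit contains the image of a saddle connection from the boundary of $\ol\cC_0$. This image has positive length, and it is a nonzero multiple of $c_1$ on $T$. Thus $c_1$ does not vanish on the new tangent space, which is therefore $\ker a$. Also, no component can be rescaled without the others, which gives primality.

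A saddle connection parallel to $a$ persists along the path. It is proportional to $a$ on $T$, so its length tends to zero. Hence it lies in $\ol\cC_0$.
\end{proof}

\noindent\textbf{Contractions}: Let $X\in\cM$ have no marked points. Let $\Gamma\ne X$ be the union of its horizontal saddle connections and horizontal cylinders, and let $U=X\setminus(\Gamma\cup\Sigma)$. Suppose that $\zeta\in T$ satisfies the following conditions:
\begin{itemize}
\item $\zeta$ agrees with $\omega$ on the relative cycles in $\Gamma$;
\item $\zeta$ vanishes on the closed curves in $U$;
\item $\Im\zeta=\sum h_ic_i^*$, summed over the horizontal cylinders, if any.
\end{itemize}
A \emph{prong} is an infinite horizontal separatrix. There is a real function $u$ on the prongs such that $\zeta$ takes the value $u(\nu')-u(\nu)$ on any path through $U$ which leaves $\Sigma$ along $\nu$ and returns along $\nu'$. It is unique up to a constant on each component of $U$. Put $d(\nu)=u(\nu)$ if $\nu$ points to the right, and $d(\nu)=-u(\nu)$ otherwise. Two consecutive prongs $\nu,\nu'$ are then joined by a straight path in the boundary of $U$ of length $d(\nu)+d(\nu')\geq 0$.

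This path, together with long initial segments of $\nu$ and $\nu'$, is one side of a thin rectangle in $U$. For $0<t\le1$, rescale $\Gamma$ by $t$ and lengthen the segment of each prong $\nu$ by $(1-t)d(\nu)$. The rectangles keep their lengths, so they can be glued back. We get a surface $X_t\in\cM$ with periods $\omega-(1-t)\zeta$. We call the limit $Y$ as $t\to0$ the \emph{contraction} of $X$. The tangent space of $\cM_Y$ is
$$T_U=\{\xi\in T:\ \xi\text{ vanishes on the relative cycles in }\Gamma\}.$$

We call the components of $\Gamma$ \emph{bubbles}. The genus of a bubble is that of a regular neighborhood. Each boundary circle of this neighborhood becomes an \emph{attaching point} of $Y$, and every marked point of $Y$ is an attaching point. If there are $n_\Gamma$ bubbles, $n_a$ attaching points and $n_Y$ components of $Y$, then the total genera satisfy
\begin{equation}\label{eq:genus}
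g=g(Y)+g(\Gamma)+(n_a-n_Y-n_\Gamma+1).
\end{equation}
The last term is the first Betti number of a connected graph, so it is nonnegative.

For small $t$, the surface $X_t$ is recovered from $Y$ by a local surgery: advance the origin of each prong $\nu$ by $t\,d(\nu)$ and insert $t\Gamma$. This surgery can be performed continuously along any path in $\cM_Y$ from $Y$ to a surface $Y'$, once $t$ is small. We denote the result by $X(Y',t)$. Its periods are those of $Y'$ plus $t\zeta$. It lies in $\cM$, because $\cM$ is closed and locally linear.

\medskip
\noindent\textbf{Mean Loss}: Let $D$ be a vertical cylinder on $Y'$. Each \emph{corner} of $D$, meaning each passage of its boundary through a zero or marked point, contains exactly one prong. On $X(Y',t)$ the width of $D$ is reduced by $t\lambda(D)$, where $\lambda(D)$ is the maximum of $d$ over the left corners plus its maximum over the right corners.

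Now rotate $Y'$ through successive half turns. The prong in a corner at $x$ then runs cyclically through all the prongs at $x$. Let $\mu(D)$ be the average of $\lambda(D)$ over a full period, and let $R_x$ be the average of $d$ over the prongs at $x$. By the formula for $d(\nu)+d(\nu')$, we have $R_x>0$ at attaching points and $R_x=0$ elsewhere. If $D$ has corners at $x$ and $y$ on opposite sides, then
\begin{equation}\label{eq:loss}
\mu(D)\ge R_x+R_y,
\end{equation}
with equality when these are its only corners.

\section{The Integral Case}\label{sec:int}

\begin{proposition}\label{prop:int}
Theorem~\ref{thm:main} holds if $\cM$ is integral.
\end{proposition}

By \cite{AN20} we may assume $r\ge3$. By Theorem~\ref{thm:filip}, $s$ is an automorphism of the principally polarized Jacobian of $X$. By the Torelli theorem \cite[Thm. 12.1]{Mi}, one of $s$ and $-s$ is induced by an involution $J$ of $X$. Take $X$ with dense orbit. If $J^*=s$, then $J^*\omega=\omega$, and Lemma~\ref{lm:cover} applies.

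So suppose that $J^*=-s$. Then $Z=X/J$ has genus $h=r-1\ge2$, and $J$ has four fixed points. Hence $\omega^2$ descends to a quadratic differential $q$ with four singularities of odd order and, say, $m$ zeros of even order. The manifold $\cM$ is contained in the corresponding quadratic double. Let $k$ be its codimension there. If $k=0$ we have Theorem~\ref{thm:main}(a), so assume $k\ge1$.

Add the fixed points of $J$ to $\Sigma$. This does not change the anti-invariant space $H^1(X,\Sigma)^-$, which is the tangent space of the quadratic double. Let $V$ be the $r$-dimensional space of anti-invariant holomorphic forms. Let $A\subset H^1(X\setminus\Sigma)^-$ be the $k$-dimensional annihilator of $T$. Since $V\subset T$ by Theorem~\ref{thm:filip}, $A$ lies in the annihilator of $V$. The latter is the space of anti-invariant meromorphic forms with at most simple poles on $\Sigma$. Let $VA$ be the span of the products $\gamma\beta$ with $\gamma\in V$ and $\beta\in A$.

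\begin{lemma}\label{lm:hopf}
For every holomorphic form $\alpha$ on $Z$, we have $\omega\,d(\alpha/\omega)\in VA$.
\end{lemma}
\begin{proof}
Let $N$ be the space of $J$-invariant quadratic differentials $\varphi$ with at most simple poles on $\Sigma$ such that the class of $\varphi/\omega$ lies in $A$. This class is zero exactly when $\varphi=\omega\,dF$ with $F$ anti-invariant. The condition on the poles then says that $F\omega$ is holomorphic. So the kernel of $N\to A$ consists of the differentials $\omega\,d(\alpha/\omega)$, and $\dim N\le h+k$.

We claim that $VA\subset N$. This is the relative form of a standard computation (compare \cite{Mo} and \cite[Sect. 3]{Ya}). Represent $\xi\in T$ by a closed form $\theta$ vanishing near $\Sigma$. The corresponding deformation of $(X,\Sigma)$ has Beltrami differential $\theta^{0,1}/\omega$. Extend $\gamma$ to a section of $V$ over $\cM$. This section stays in the flat bundle $T$, so its derivative along $\xi$ pairs to zero with $\beta$. Modulo holomorphic forms the derivative is $\gamma\theta^{0,1}/\omega$. Thus $\int(\gamma\beta/\omega)\wedge\theta=0$, which proves the claim.

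Multiplication $V\times A\to N$ has no zero divisors, so Hopf's lemma \cite[Ch. III]{ACGH} gives $\dim VA\ge r+k-1=h+k$. Therefore $VA=N$.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:int}}
\begin{proof}
By Lemma~\ref{lm:cover}, it suffices to find a nontrivial automorphism preserving $\omega$ on almost every surface of $\cM$.

\medskip
\noindent\underline{Case $k\ge2$.} We have $V=H^0(Z,K_Z\otimes L)$, where $L$ is the line bundle of degree two that defines the double cover. This is a base point free system of degree $2h$, and it maps $Z$ to $\bP^h$.

Suppose that this map is birational. By the General Position Theorem \cite[Ch. III]{ACGH}, the divisor $\Delta$ of a general $\gamma\in V$ consists of $2h$ points in general linear position in a hyperplane. The restriction $V|_\Delta$ has dimension $h$. The restriction of $VA$ has dimension at most $h$, since its kernel contains $\gamma A$. Take independent $\beta,\beta'\in A$, with $\Delta$ avoiding their zeros and poles. Then multiplication by $\beta'/\beta$ preserves $V|_\Delta$. The points of $\Delta$ are eigenvectors of the dual map, which must therefore be scalar. So $\beta'/\beta$ is constant on $\Delta$. Two general points of $Z$ lie in such a divisor, so $\beta'/\beta$ is constant, a contradiction.

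The image of $Z$ has degree at least $h$, so the map is a double cover of a rational normal curve. Hence $Z$ is hyperelliptic and $L$ is the hyperelliptic bundle. As $h\ge2$, all sections of $L^2$ come from $\bP^1$. So $X$ is the fiber product of $Z$ with a double cover $\bP^1\to\bP^1$, and is hyperelliptic. The product of $J$ with the hyperelliptic involution preserves $\omega$.

\medskip
\noindent\underline{Case $k=1$.} Let $\beta$ span $A$. By Lemma~\ref{lm:hopf}, for each $\alpha$ there is $\gamma\in V$ with
$$\omega\,d(\alpha/\omega)=\gamma\beta .$$
For general $\alpha$, the left side has a simple pole at each of the $2m$ points over the even zeros. It has order zero at the fixed points of $J$, where $\alpha$ has a simple zero and $\omega$ has even order. So $\beta$ has $2m$ poles and $4h+2m$ zeros, and none of its zeros is in $\Sigma$.

Let $y\in Z$ lie under a zero of $\beta$. Then every $\alpha$ which vanishes at $y$ vanishes there at least twice. So $Z$ is hyperelliptic and $y$ is a Weierstrass point. Some $\alpha$ vanishes at $y$ exactly twice, so the zero of $\beta$ is simple. We have found $2h+m$ Weierstrass points, none singular for $q$, at which every $d(\alpha/\omega)$ vanishes.

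Let $\iota$ be the hyperelliptic involution of $Z$ and let $f=q/\iota^*q$. Dividing numerator and denominator by $\alpha^2$ shows that $f=1$ and $df=0$ at these points. If $f$ is constant, then $\iota$ preserves $q$ and lifts to the desired automorphism.

Suppose that $f$ is not constant. Its zeros and poles form $n$ pairs exchanged by $\iota$, and each pair contains a singularity of $q$. The form $df/f$ has $2h-2+2n$ zeros. It is $\iota$-anti-invariant, so it vanishes at least twice at each of our $2h+m$ points. Since $f\circ\iota=1/f$, the critical values of $f$ other than $0,\infty,\pm1$ form at most $n-h-m-1$ pairs $\{c,1/c\}$. So $(Z,f)$ depends on at most that many parameters. At most $4+m-n$ singularities of $q$ remain to be placed. Hence, up to scale, such surfaces depend on at most $3-h\le1$ parameters, and they have measure zero in $\cM$.
\end{proof}

\section{Affine Manifolds With Rel}\label{sec:rel}

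From now on $\cM$ has rank $r\ge3$, genus $g=2r-1$, and no marked points. We make the following induction hypothesis.
\begin{itemize}
\item[(IH)] Theorem~\ref{thm:int} holds in all dimensions smaller than $\dim\cM$.
\end{itemize}

\begin{proposition}\label{prop:rel}
Assume (IH). If $\cM$ has rel, then it is integral.
\end{proposition}

\begin{lemma}\label{lm:relcontr}
In the setting of Lemma~\ref{lm:collapse}, let $\rho$ be a real rel vector with $\rho(a)\ne0$, and rotate so that $a$ is horizontal. Then $\Gamma$ is a graph in $\ol\cC_0$, none of whose edges is a loop. The surface $X$ has a contraction $Y$ with $\zeta$ a multiple of $\rho$. Moreover, $Y$ is connected and $\cM_Y$ has rank $r$.
\end{lemma}
\begin{proof}
Normalize $\rho(a)=\omega(a)$. By genericity, $\rho$ agrees with $\omega$ on every horizontal saddle connection. Since $\rho$ vanishes on closed curves, there is no closed chain of equally oriented horizontal saddle connections. So there are no horizontal loops or cylinders, the horizontal flow is minimal, and we may take $\zeta=\rho$. We have $T_U=\ker a$ and $T=T_U\oplus\bC\rho$, so the rank is $r$.

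By Lemma~\ref{lm:collapse} and minimality, the collapse pinches exactly a neighborhood of $\Gamma$. It therefore has as many components as $Y$. It is connected, since it lies in a prime affine manifold of rank $r$ and $g<2r$.
\end{proof}

\begin{lemma}\label{lm:three}
In the situation of Lemma~\ref{lm:relcontr}, $\cM$ is integral unless the following holds. Up to free marked points, $\cM_Y$ is a quadratic double of a stratum with at least six singularities of odd order, and some bubble has three attaching points which are fixed by $J$.
\end{lemma}
\begin{proof}
If $g(Y)=g$, then $\cM$ and $\cM_Y$ have the same homology lattice and the same form $B$, and (IH) applies. Otherwise $r\ge g(Y)/2+1$, and Theorem~\ref{thm:known}(b) applies.

Since $T=T_U\oplus\bC\rho$, the rel vectors of $\cM_Y$ are rel vectors of $\cM$. A path in $Y$ between two attaching points of one bubble closes up in $X$, so all these rel vectors vanish on it. If $\cM_Y$ is a component of a stratum, this shows that each bubble has one attaching point. Then $B$ is the pullback of the intersection form of $Y$, and we are done.

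Otherwise $\cM_Y$ is a quadratic double up to free marked points, and $J$ has $4r-2g(Y)+2\ge6$ fixed points. Each free marked point, and each pair of zeros or marked points exchanged by $J$, supports a rel vector. So a bubble with several attaching points is attached only at fixed points of $J$. A cycle $x$ on $X$ thus gives a chain $\bar x$ on $Y$ whose boundary consists of fixed points. On $T_U$ it equals half of the cycle $\bar x-J\bar x$. Hence
$$2B(x,y)=\tfrac12\,(\bar x-J\bar x)\cdot(\bar y-J\bar y).$$

Suppose that no bubble has three attaching points. Join the pairs of attaching points by disjoint arcs in $Y/J$, and let $e_i$ be lifts of these arcs. Then $\bar x$ is an integer combination of closed curves and of the $e_i$. The circles $e_i-Je_i$ are disjoint. If $c$ is closed and $c'$ is an anti-invariant cycle, then $(c-Jc)\cdot c'=2\,c\cdot c'$. So the intersection number above is even.
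\end{proof}

To deal with three attaching points, we degenerate again along a simpler cylinder. Cylinders of a quadratic differential are always taken to contain no poles in their interior.

\begin{lemma}\label{lm:E}
Let $\cQ$ be a stratum with at least six singularities of odd order, and choose three of them on some surface in $\cQ$. This surface can be deformed in $\cQ$ to one with a cylinder $E$ such that
\begin{itemize}
\item one side of $E$ is a single saddle connection from a zero to itself;
\item the other side is either of the same kind at a different zero, or is folded onto a segment joining two poles;
\item one of the three chosen singularities lies on $\partial E$.
\end{itemize}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:E}.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:rel}}
\begin{proof}
Let $\rho\neq0$ be a rational rel vector. By \cite[Lem. 8.6]{Wr15}, on a horizontally periodic surface with the largest possible number of cylinders we can write $\rho=\sum t_ic_i^*$. After changing the sign of $\rho$, some class $\cC$ contains a cylinder with $t_i>0$. A small deformation along $\sqrt{-1}\,\rho$ changes $\tau_\cC$ by a nonzero multiple of $\eta=\sum_{C_i\in\cC}t_ic_i^*$, so $\eta\in T$. Pass to a nearby generic surface. There $\rho$ still takes the value $t_i$ on the saddle connections joining the two sides of $C_i$. So Lemma~\ref{lm:relcontr} gives a contraction $Y$.

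We may assume that $Y$ has the exceptional form of Lemma~\ref{lm:three}. Apply Lemma~\ref{lm:E} to the three attaching points. Lift the deformation to $\cM_Y$, make $E$ vertical, and move the marked points not fixed by $J$ away from the preimage of $\ol E$. Call the resulting surface $Y'$. The preimage of $E$ gives either one simple cylinder, or two cylinders of equal width exchanged by $J$. Each has a side with just one corner, and the sum $\eta'$ of the duals of their core curves lies in $T_U$. One of them has a corner at an attaching point. By \eqref{eq:loss}, after some half turns it has $\lambda>0$.

Now consider $X(Y',t)$. If the two cylinders were adjacent on $Y'$, their common side contained an attaching point, and they are now separated by a strip. So no saddle connection lies on two of their sides. A narrowest one of these cylinders has $\lambda>0$, and the rel vector $\zeta$ takes the value $\pm\lambda\neq0$ on the saddle connections $a'$ joining its two sides. All of this remains true on a nearby generic surface.

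Apply Lemma~\ref{lm:relcontr} to $\eta'$ and $a'$. Each edge of the new graph crosses just one of the cylinders, and must start at its single corner. So the graph has at most two edges and no loops. Its bubbles have at most two attaching points, and $\cM$ is integral by Lemma~\ref{lm:three}.
\end{proof}

\section{Getting a Prime Contraction}\label{sec:prime}

In this section $\cM$ has no rel and is not geminal.

\begin{proposition}\label{prop:prime}
There is a generic $X\in\cM$ with a horizontal class of at least two cylinders, and a contraction $Y$ of $X$, such that $\cM_Y$ is prime and contains a surface with an exceptional class.
\end{proposition}

In the next four lemmas, $X$ is any generic surface with a horizontal class $\cC$. We write $c$ for the core curve of one of its cylinders and $a$ for a saddle connection joining the two sides of that cylinder.

\begin{lemma}\label{lm:P}
There is an orthogonal splitting $T=P\oplus T_U$ into symplectic subspaces, where $P$ is a plane which contains $\tau_\cC$ and vanishes on the closed curves in $U$. The $P$-component $\zeta$ of $\omega$ defines a contraction $Y$, and $\cM_Y$ has rank $r-1$ and no rel.
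\end{lemma}
\begin{proof}
Apply Lemma~\ref{lm:collapse} to a rational multiple of the line spanned by $\tau_\cC$. With genericity, it gives $T_U=\ker c\cap\ker a$. The orthogonal of $\ker c$ is spanned by $\tau_\cC$. Let $\rho$ span the orthogonal of $\ker a$. Since $\tau_\cC(a)\ne0$, these two vectors span a symplectic plane $P$ with orthogonal $T_U$.

The vector $\rho$ spans the radical of $\ker a$, so by Theorem~\ref{thm:bdry}(a) it has no absolute periods on the collapse. Thus both $\rho$ and $\tau_\cC$ vanish on closed curves in $U$. Finally, $\Im\zeta=\tau_\cC$, because both lie in $P$ and they agree on $c$ and $a$.
\end{proof}

We call $Y$ the contraction of $\cC$. For a class in another direction we rotate first. The surfaces $X(Y',t)$ and their images under $\GL$ fill an open subset of $\cM$. So, for almost every $Y'$, the surface $X(Y',t)$ is generic and $Y'$ is the contraction of $\cC$ on it.

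\begin{lemma}\label{lm:classes}
For small $t$, a class on $Y'\in\cM_Y$ is also a whole class on $X(Y',t)$, with the same ratios of heights and of circumferences.
\end{lemma}
\begin{proof}
Since $P$ vanishes on closed curves in $U$, core curves which are proportional on $T_U$ are proportional on $T$. Conversely, let $\cD$ be the class on $X(Y',t)$ of a cylinder of $Y'$. Then $\tau_\cD$ is orthogonal to $P$, so it lies in $T_U$ and $\cD$ avoids $\Gamma$. By Lemma~\ref{lm:rigid}, the ratios in $\cD$ are constant as $t\to0$, so all its cylinders survive on $Y'$.
\end{proof}

\begin{lemma}\label{lm:hodge}
Every bubble contains a cylinder and has positive genus. Moreover, $P$ vanishes on every path through $U$ joining two zeros that are not in $\Gamma$.
\end{lemma}
\begin{proof}
Let $\gamma_t$ be the holomorphic form on $X_t$ whose real part has absolute class $p(\tau_\cC)$. By Theorem~\ref{thm:filip}, its relative class lies in $T$, and so has real part $\tau_\cC$. The class $\tau_\cC$ is represented by the form $t^{-1}dy$ on the cylinders of $\cC$, whose $L^2$ norm does not depend on $t$. So the $\gamma_t$ are bounded in $L^2$.

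As $t\to0$, the surfaces $X_t$ converge conformally to a nodal curve. Its components are those of $Y$, together with one compact surface for each bubble, obtained by attaching half-planes to the bubble and filling in the punctures. Along a subsequence, $\gamma_t$ converges away from the nodes to a form $\gamma$ which is holomorphic on each component. On $Y$, and on any bubble without cylinders, $\Re\gamma$ has no periods, so $\gamma=0$ there.

The $T_U$-component of $[\gamma_t]$ is determined by the periods of closed curves in $U$, so it tends to zero. The $P$-component is determined by the periods of $c$ and $a$, so it converges. Thus $[\gamma_t]\to\xi\in P$, with $\Re\xi=\tau_\cC$. By the Riemann bilinear relations, $\|\gamma\|^2$ is a multiple of $\sum h_i\Im\xi(c_i)$. Since $\xi(a)\ne0$, we have $\gamma\ne0$, and so $\Im\xi(c)\neq0$. Hence $\Re\xi$ and $\Im\xi$ span $P$.

It follows that $P$ vanishes on each path between zeros which lies in a component where $\gamma=0$. This proves the last claim. It also excludes bubbles without cylinders, because $\zeta\in P$ is nonzero on horizontal saddle connections. Finally, the boundary circles of a bubble have period zero while core curves do not, so a bubble containing a cylinder is not planar.
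\end{proof}

\begin{lemma}\label{lm:two}
Every prime factor $\cN$ of $\cM_Y$ contains a surface with a class of at least two cylinders.
\end{lemma}
\begin{proof}
Suppose not. By Lemma~\ref{lm:classes}, every cylinder on $\cN$ is then free, both for $\cN$ and for $\cM$. Twisting a cylinder changes the absolute periods on one component only, so the surfaces of $\cN$ are connected by Theorem~\ref{thm:bdry}(b).

Take a horizontally periodic surface in $\cN$. If it has several horizontal cylinders, shear one of them so that no vertical saddle connection crosses it, and reduce its height to zero. The surface does not degenerate. Repeating this, we reach a surface with one horizontal cylinder. Each horizontal saddle connection lies on both of its sides, so its closure contains a simple cylinder crossing it once. The surgery preserves the horizontal foliation, so this configuration persists on a surface $X(Y',t)$. By Theorem~\ref{thm:known}(e), $\cM$ is geminal, a contradiction.
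\end{proof}

\subsection*{Proof of Proposition~\ref{prop:prime}}
\begin{proof}
We start with a remark. Let $\cA$ and $\cD$ be disjoint classes on a generic surface. Stretch $\cA$ by a large generic amount. Saddle connections parallel to $\cD$ are killed by $\tau_\cA$, so they avoid $\cA$. Hence the stretching changes neither the set $\Gamma$ nor the function $u$ attached to $\cD$. Contracting $\cD$ moves the origins of the prongs by at most $\max|u|$. So after stretching, $\cA$ survives on the contraction of $\cD$. By Lemmas~\ref{lm:rigid} and \ref{lm:classes}, it is a class there, with the same ratios.

By Lemma~\ref{lm:rigid}, some generic surface has an exceptional class $\cA$. Applying Lemmas~\ref{lm:two} and \ref{lm:classes} to its contraction gives a generic surface on which $\cA$ is disjoint from a class with at least two cylinders. By the remark, there exists a class $\cC$ with at least two cylinders, with contraction $Y$, such that some prime factor $\cN_1$ of $\cM_Y$ has an exceptional class. Choose these data with $\dim\cN_1$ maximal. We will show that $\cN_1=\cM_Y$.

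Suppose there is another prime factor $\cN_2$. Let $U_i\subset U$ be the union of the components belonging to $\cN_i$, and let $T_i\subset T_U$ be its tangent space. By Lemma~\ref{lm:two}, after replacing $X$ by a generic $X(Y',t)$, we have an exceptional class $\cA$ in $U_1$ and a class $\cD$ of at least two cylinders in $U_2$. Let $\Gamma'$, $U'$ and $P'$ be the objects attached to $\cD$.

The form equal to $dy$ on $U_1$ and to zero elsewhere represents an element of $T_1$. It vanishes on the core curves of $\cD$, and hence on all saddle connections parallel to $\cD$. These are not horizontal, so they avoid $U_1$. Thus $U_1\subset U'$. For the same reason, $U'$ contains the interior of any horizontal saddle connection $e$ in the boundary of $U_1$.

Let $U'=\bigsqcup U'_j$ and $T_{U'}=\bigoplus T'_j$ be given by the prime factors of the contraction of $\cD$. The restriction of an element of $T_1$ to $U_1\cap U_j'$ lies in $T$, and hence in $T_1$. As $\cN_1$ is prime, $U_1$ lies in a single $U_j'$, say $U_1'$. So $T_1\subset T_1'$.

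If $T_1=T'_1$, then every $T'_j$ vanishes on $e$. This says that $\tau_\cC$ is orthogonal to $T_{U'}$, so that $\tau_\cC\in P'$. But $\tau_\cC$ vanishes on the relative cycles in $\ol\cD$, so $\tau_\cC\in T_{U'}$. This is impossible, so $\dim T_1'>\dim T_1$. By the remark, we can arrange that $\cA$ survives in the factor with tangent space $T_1'$. This contradicts maximality.
\end{proof}

\section{Affine Manifolds Without Rel}\label{sec:norel}

\begin{proposition}\label{prop:norel}
Assume (IH). If $\cM$ has no rel, then it is integral.
\end{proposition}

If $\cM$ is geminal, this follows from Theorem~\ref{thm:known}(d) and Lemma~\ref{lm:cover}. Otherwise, let $X$, $\cC$ and $Y$ be given by Proposition~\ref{prop:prime}.

\begin{lemma}\label{lm:cases}
One of the following occurs.
\begin{itemize}
\item I) $Y$ has two components $Y_1,Y_2$ of genus $r-1$. There is one bubble, of genus one, attached once to each. The class $\cC$ has two cylinders, whose core curves cut $X$ into two pieces $X_1,X_2$, with $X_j$ containing the component $U_j$ of $U$ that gives $Y_j$.
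\item II) $Y$ is connected and has genus at most $2r-3$.
\end{itemize}
\end{lemma}
\begin{proof}
Each component of $Y$ has genus at least $r-1$. By \eqref{eq:genus} and Lemma~\ref{lm:hodge}, $g(Y)\le2r-2$. If the inequality is strict, we are in Case II). Otherwise there is a single bubble, of genus one, attached once to each component of $Y$. The core curves of $\cC$ cut this torus into at least two annuli. By Gauss--Bonnet, an annulus in $X$ with geodesic boundary contains no zeros, so each of these annuli contains a puncture. There are at most two punctures, which gives Case I).
\end{proof}

\subsection{Case I)}

Here $H_1(X;\Z)=\Lambda_0\oplus\Lambda_1\oplus\Lambda_2$ orthogonally, where $\Lambda_0$ comes from the bubble and $\Lambda_j=H_1(Y_j;\Z)$ for $j=1,2$. The plane $P$ vanishes on $\Lambda_1\oplus\Lambda_2$, so $p(P)$ is dual to $\Lambda_0$. Thus $B(x,\cdot)$ is integer valued for $x\in\Lambda_0$.

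By Theorem~\ref{thm:bdry}(b), $T_U$ maps isomorphically onto each $H^1(Y_j)$. So every class $\cA$ on a surface of $\cM_Y$ has cylinders in both components. Its core curves in $Y_j$ all represent the same element $c^j\in\Lambda_j$.

\begin{lemma}\label{lm:core}
The functionals $2B(c^1,\cdot)$ and $2B(c^2,\cdot)$ are integer valued on $H_1(X;\Z)$.
\end{lemma}
\begin{proof}
Since $\cM_Y$ has rank at least two, $\cA$ does not cover a nearby generic surface. On a square-tiled surface near that one, there is therefore a second class $\cD$ parallel to $\cA$, and so disjoint from it. Let $d^j\in\Lambda_j$ be its core curves. We collapse $\cD$ on a generic surface $X(Y',t)$, along a saddle connection $a$.

Let $W$ be the pinched subsurface, which lies in a small neighborhood of $\ol\cD$. Let $K_j$ be the image of $H_1(W\cap X_j)$ in $H_1(X;\R)$. Since $W$ avoids the core curves of $\cC$, the image of $H_1(W)$ is $K=K_1+K_2$. The first homology of the collapse is $K^\perp/(K\cap K^\perp)$.

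Let $\rho$ be a real vector spanning the radical of $\ker a$. It vanishes on $K$ and on $K^\perp$ by Theorem~\ref{thm:bdry}(a), so $p(\rho)$ is dual to a nonzero $v\in K\cap K^\perp$. As in the proof of Lemma~\ref{lm:P}, $\langle\tau_\cD,\rho\rangle\neq0$, so $v\cdot d^j\ne0$ for both $j$. But $K_1\cdot d^2=K_2\cdot d^1=0$. Hence $K_j\cdot d^j\ne0$ for both $j$, and $\dim K\ge2$.

The collapse therefore has genus at most $g-2=2(r-1)-1$. It lies in a prime affine manifold of rank $r-1$, so it is connected and (IH) applies to it. Integer classes $x,y\in K^\perp$ are represented by cycles avoiding $W$. As $\rho(x)=\rho(y)=0$, both $\xi_x$ and $\xi_y$ lie in $p(\ker a)$, so $B(x,y)$ may be computed on the collapse. Thus $2B$ is integer valued on the integer classes in $K^\perp$.

The elements of $K_j$ are multiples of $a$ on $T$, and $T_U$ maps onto $H^1(Y_j)$. So the projection of $K_j$ to $H_1(Y_j;\R)$ is a line. It is spanned by a simple closed curve $\alpha^j\subset W\cap X_j$ with $\alpha^j\cdot d^j\ne0$. This curve avoids the core curves of $\cA$, and it is not homologous to $\pm c^j$, because $c^j\cdot d^j=0$. Hence $\alpha^j$ and $c^j$ are part of a basis of $\Lambda_j$. Choose $y_j\in\Lambda_j$ with $\alpha^j\cdot y_j=0$ and $c^j\cdot y_j=1$. Then $c^1,c^2,y_1,y_2$ all lie in $K^\perp$.

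Finally, $\xi_{c^i}$ is a multiple of $p(\tau_\cA)$. So there are numbers $m_1,m_2$ with
$$2B(c^i,y)=m_1\,(c^1\cdot y)+m_2\,(c^2\cdot y)\qquad\text{for all }y\in H_1(X).$$
Taking $y=y_j$ shows that $m_j\in\Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norel} in Case I)]
Forget the marked points. By Theorem~\ref{thm:known}(a), $Y_j$ ranges over a dense subset of a component of a stratum or of a hyperelliptic locus, in either case without rel. This locus contains a horizontally periodic surface with one cylinder. For strata, see \cite{KZ}. For a hyperelliptic locus, take the double cover of a sphere made from one cylinder, with one side folded onto a segment and the other onto a tree, as in Appendix~\ref{app:sym}.

The homology of such a surface is generated by the horizontal core curve and the core curves of simple cylinders crossing one horizontal saddle connection each. These cylinders persist on nearby surfaces. By Lemma~\ref{lm:core}, $2B(x,\cdot)$ is integer valued for all $x\in\Lambda_j$, so $\cM$ is integral.
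\end{proof}

\subsection{Case II)}

\begin{lemma}\label{lm:klein}
The surfaces of $\cM_Y$ are unramified double covers $\phi:Y\to H$, where $H$ ranges over the quadratic double of a genus zero stratum all of whose singularities have odd order. There are at most two attaching points, and they lie over Weierstrass points of $H$.
\end{lemma}
\begin{proof}
By (IH), Proposition~\ref{prop:int} and Theorem~\ref{thm:known}(b), the conclusion of Theorem~\ref{thm:A} holds for $\cM_Y$ with its marked points forgotten. Recall that $\cM_Y$ has no rel and has an exceptional class. By Lemma~\ref{lm:rigid}, it is not a component of a stratum or a quadratic double. So $g(Y)=2r-3$ by Theorem~\ref{thm:known}(b), and Theorem~\ref{thm:known}(c) excludes the holonomy double covers of a non-hyperelliptic component. The holonomy double covers of a hyperelliptic component are translation covers. By Lemma~\ref{lm:cover}, we are therefore in the case of Theorem~\ref{thm:main}(b), with covers $\phi:Y\to H$.

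Mark on $H$ the images of the marked points, and apply Theorem~\ref{thm:known}(b). If $H$ ranged over a component of a stratum without marked points, each class on $Y$ would be the preimage of one cylinder, and would not be exceptional. So $H$ ranges over a quadratic double. Its rank equals its genus, so the quotient has genus zero. There is no rel, so all zeros and marked points of $H$ are Weierstrass points. Finally, \eqref{eq:genus} and Lemma~\ref{lm:hodge} give $2=g(\Gamma)+n_a-n_\Gamma\ge n_a$.
\end{proof}

Let $q$ be the quadratic differential on the sphere, and let $\cB$ be the set of its $2r$ singularities. The cover $\phi$ is given by a partition of $\cB$ into two nonempty sets $\cB_1,\cB_2$ of even size, which we call \emph{colors}. Explicitly, $Y$ is the curve
$$y_1^2=\prod_{b\in\cB_1}(z-b),\qquad y_2^2=\prod_{b\in\cB_2}(z-b),$$
and the deck involution $\delta$ of $\phi$ changes the signs of both $y_1$ and $y_2$. Each point of $\cB$ has two preimages, which are exchanged by $\delta$. By Lemma~\ref{lm:hodge}, we can normalize $u$ to vanish at all prongs not based at attaching points. The surgery then takes place only near the attaching points.

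\begin{lemma}\label{lm:sym}
The attaching points are the two preimages of a single point $w\in\cB$, and $q$ has a zero $z_0\ne w$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:sym}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norel} in Case II)]
Write $B=B_P+B_U$ according to the splitting $T=P\oplus T_U$. A cycle $x$ on $X$ gives a chain $\bar x$ on $Y$, and $\phi_*\bar x$ is closed by Lemma~\ref{lm:sym}. Pullback identifies $H^1(H)$ with $T_U$ and doubles the intersection form. Hence
\begin{equation}\label{eq:BU}
2B_U(x,y)=\phi_*\bar x\cdot\phi_*\bar y\in\Z .
\end{equation}
It remains to treat $B_P$. For this we make a degeneration which leaves the bubbles intact.

The differential $q$ has at least five poles, so at least four besides $w$. Among those four we can find two, $b_1$ and $b_2$, which have the same color but are not a whole color. Indeed, either three of the four share a color, or two of them have the color of $w$. Let $z_0,b_1,b_2$ collide on the sphere. They merge into a singularity of odd order at least $-1$ with the color of $z_0$, and both colors remain nonempty. So the surfaces of $\cM_Y$ converge to a connected unramified double cover $Y_0\to H_0$, where $H_0$ has genus $r-2$.

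The collision happens away from $w$, so the surgery can be performed along the whole family with one small value of $t$. We get surfaces in $\cM$ converging to a connected surface $X_0$ of genus $g-2$. The vanishing cycles are closed curves in $U$ and paths through $U$ between the zeros over $z_0$. By Lemmas~\ref{lm:P} and \ref{lm:hodge}, $P$ vanishes on them. So the tangent space at $X_0$ is $P\oplus T_0$, where $T_0$ is the pullback of $H^1(H_0)$. The rank is $r-1$, and (IH) applies.

Formula \eqref{eq:BU} also holds for $T_0$, so $2B_P$ is integer valued on $H_1(X_0;\Z)$. Since $Y_0$ is connected, every integer cycle on $X$ can be made to avoid the pinched region by adding closed curves in $U$. This does not change $B_P$. So $2B_P$ is integer valued on $H_1(X;\Z)$, and $\cM$ is integral.
\end{proof}

\subsection{Proof of the Main Theorems}
\begin{proof}
We prove Theorem~\ref{thm:int} by induction on the dimension, and we may forget marked points. If the rank is at least $g/2+1$, then $\cM$ is a component of a stratum or a quadratic double, and so is integral. Otherwise $g=2r-1$. If $r=1$, then $s$ is the identity. If $r=2$, then by \cite[Thm. 1.1]{AN20} the surfaces of $\cM$ have an involution $J$ with four fixed points and $J^*\omega=-\omega$, so $s=-J^*$. If $r\ge3$, we apply Proposition~\ref{prop:rel} or Proposition~\ref{prop:norel}.

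Theorem~\ref{thm:main} now follows from Proposition~\ref{prop:int}. Combining it with Theorem~\ref{thm:known}(b) gives Theorem~\ref{thm:A}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lm:E}}\label{app:E}

Disconnected strata of quadratic differentials have at most four singularities \cite{La,CM}, so $\cQ$ is connected. It stays connected when one singularity of a given order is marked \cite[Sect. 4]{Bo}. So it suffices to construct one surface in $\cQ$ with a cylinder $E$ of the required shape whose boundary contains a singularity of the same order as one of the three. We use the fact that every list of orders with sum $4h-4$ and at least four odd entries is realized in genus $h$ \cite{MS}.

For $k\ge1$, consider
\begin{equation}\label{eq:model}
(z-1)^k\,dz^2/z^2 .
\end{equation}
It has a half-infinite cylinder at $0$. The boundary of this cylinder is a graph on the sphere with one vertex. By Gauss--Bonnet, each face of the graph contains $0$ or $\infty$, so the graph is a single loop. If $k$ is odd, a neighborhood of $\infty$ is isometric to the exterior of a disc in the cone $z^{k-2}dz^2$. We may therefore cut out a disc around a singularity of order $k-2$ on any surface and glue in a rescaled copy of \eqref{eq:model}. This creates a half-infinite cylinder, of any small circumference, bounded by one loop at a zero of order $k$.

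If $k$ is even, multiply \eqref{eq:model} by $(1-\varepsilon z)^{-1}$ with $\varepsilon$ small. The boundary is still one loop. This model replaces a singularity of order $k-3$ by a zero of order $k$ and a pole.

If $\cQ$ has at least two poles, we cut off the half-infinite cylinder and fold its end onto a segment, which creates two poles. When one of the three chosen singularities is a zero, we take $k$ to be its order. When all three are poles, we take $k$ to be the order of any zero, and the third pole is available if $k$ is even.

If $\cQ$ has at most one pole, then two of the chosen singularities are zeros, and the genus is positive. We create two half-infinite cylinders on a surface of genus one less, cut them off, and glue them together.

In each case the surface we start from has at least four singularities of odd order, so it exists. \qed

\section{Proof of Lemma~\ref{lm:sym}}\label{app:sym}

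Let $k_b$ be the order of $q$ at $b\in\cB$. We begin with three observations.

\medskip
\noindent\textbf{Building Cylinders}: The core curve of a cylinder $E$ on the sphere splits $\cB$ into two sets, each of total order $-2$. Conversely, let $S\subset\cB$ have total order $-2$. We can close off one side of a cylinder with the singularities of $S$ in two ways.
\begin{itemize}
\item Fold the side onto a plane tree with valences $k_b+2$. Such a tree exists because the valences sum to $2|S|-2$. Each pole in $S$ then gives exactly one corner.
\item Given a zero $b_0\in S$, use $\prod_{b\in S}(z-b)^{k_b}dz^2$ with the other points of $S$ close together. This is a perturbation of \eqref{eq:model} in the coordinate $1/z$, so the side is a single loop at $b_0$.
\end{itemize}
The genus zero stratum with labelled singularities is connected. So every surface built in this way lies under a surface of $\cM_Y$.

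\medskip
\noindent\textbf{Changing Lifts}: Suppose that $w\ne w'$ have the same color, say $\cB_1$. Their preimages are distinguished by the sign of $y_2$. Moving a point of $\cB_2$ once around $w'$ exchanges the preimages of $w'$ and fixes those of $w$.

\medskip
\noindent\textbf{Comparing Losses}: By Lemmas~\ref{lm:rigid} and \ref{lm:classes}, the cylinders on $Y$ over a vertical cylinder $E$ form a class, and their mean losses $\mu$ are proportional to their widths. By \eqref{eq:loss} and the normalization of $u$, we have $\mu>0$ for a cylinder with a corner at an attaching point, and $\mu=0$ for any other. So \emph{either all or none of the cylinders of a class touch an attaching point}.

\medskip
Now let $E$ be a cylinder lying under an exceptional class. It has two or four isometric lifts. Two lifts can be part of one cylinder of $Y$ only across a side of $E$ that is folded onto a segment between two poles, and at most one side is of this kind. So there are four lifts, which means that each side has an even number of points of each color. Moreover, one of the following holds:
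\begin{itemize}
\item[(i)] both sets in the splitting $\cB=S\sqcup S'$ given by $E$ contain a zero;
\item[(ii)] one set consists of two poles of the same color, and there is an attaching point over one of them.
\end{itemize}
Once the first claim of the lemma is known, the second follows, since in (i) there are two zeros and in (ii) the point $w$ is a pole.

Suppose the first claim is false. Then there is an attaching point $x$ over a point $w$, and possibly a second one $x'$ over a point $w'\ne w$.

\medskip
\noindent\underline{Case (i).} We build a new cylinder with the same splitting. If a side contains one of $w,w'$ which is a zero, we make that side a single loop at such a zero. Otherwise we use a tree. Then each of $w,w'$ gives at most one corner, and at least one of them gives a corner. The four lifts are distinct cylinders of $Y$.

The deck group $(\Z/2)^2$ of $Y\to\bP^1$ permutes the lifts simply transitively. If $w$ gives a corner, the lifts touching $x$ form one orbit of the stabilizer of $x$. This stabilizer has order two and depends only on the color of $w$. The same holds for $x'$. If there are two such orbits and the colors differ, the orbits intersect. If the colors agree, we make the orbits equal by changing lifts. In all cases some lift touches an attaching point and some lift does not, a contradiction.

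\medskip
\noindent\underline{Case (ii).} We may assume that the two poles are $w$ and $b$. Build a cylinder with one side folded onto a segment from $w$ to $b$, and the other a single loop at a zero $z_0$. Its lifts are joined in pairs into two bands $D_1,D_2$ of equal width, with $x$ on the middle circle of $D_1$. So $D_1$ consists of two cylinders touching $x$. If $x'$ does not exist, or if $w'\notin\{b,z_0\}$, then $D_2$ is a cylinder touching no attaching point, a contradiction.

If $w'\in\{b,z_0\}$ has the color of $w$, then the closure of each band contains exactly one preimage of $w'$. By changing lifts we put $x'$ in the closure of $D_1$, and get the same contradiction.

It remains to consider $w'=z_0$ of the other color. Then each band has one corner at $x'$ and one at $\delta x'$. By the equality case of \eqref{eq:loss}, $\mu(D_2)=R_{x'}$, while the mean losses of the two halves of $D_1$ add up to $R_{x'}+2R_x$. These must be equal, which contradicts $R_x>0$. \qed

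\begin{thebibliography}{ACGH}
\small
\bibitem[Ap18]{Ap18} P. Apisa, \emph{$\mathrm{GL}_2\R$ orbit closures in hyperelliptic components of strata}, Duke Math. J. 167 (2018).
\bibitem[Ap20]{Ap20} P. Apisa, \emph{$\mathrm{GL}(2,\R)$-invariant measures in marked strata: generic marked points, Earle--Kra for strata, and illumination}, Geom. Topol. 24 (2020).
\bibitem[Ap24]{Ap24} P. Apisa, \emph{A short proof of the classification of higher rank invariant subvarieties in genus three}, arXiv:2409.07603.
\bibitem[AW21]{AW21} P. Apisa and A. Wright, \emph{Marked points on translation surfaces}, Geom. Topol. 25 (2021).
\bibitem[AW22]{AW22} P. Apisa and A. Wright, \emph{Generalizations of the Eierlegende-Wollmilchsau}, Camb. J. Math. 10 (2022).
\bibitem[AW23]{AW23} P. Apisa and A. Wright, \emph{High rank invariant subvarieties}, Ann. of Math. 198 (2023), arXiv:2102.06567.
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.
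\bibitem[AN16]{AN16} D. Aulicino and D.-M. Nguyen, \emph{Rank two affine submanifolds in $\mathcal H(2,2)$ and $\mathcal H(3,1)$}, Geom. Topol. 20 (2016).
\bibitem[AN20]{AN20} D. Aulicino and D.-M. Nguyen, \emph{Rank 2 affine manifolds in genus 3}, J. Differential Geom. 116 (2020), arXiv:1612.06970.
\bibitem[ANW]{ANW} D. Aulicino, D.-M. Nguyen and A. Wright, \emph{Classification of higher rank orbit closures in $\mathcal H^{\rm odd}(4)$}, J. Eur. Math. Soc. 18 (2016).
\bibitem[AEM]{AEM} A. Avila, A. Eskin and M. M\"oller, \emph{Symplectic and isometric $\mathrm{SL}(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).
\bibitem[Bo]{Bo} C. Boissy, \emph{Classification of Rauzy classes in the moduli space of Abelian and quadratic differentials}, Discrete Contin. Dyn. Syst. 32 (2012).
\bibitem[CM]{CM} D. Chen and M. M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
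\bibitem[CW]{CW} D. Chen and A. Wright, \emph{The WYSIWYG compactification}, J. Lond. Math. Soc. 103 (2021).
\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).
\bibitem[Fi1]{Fi1} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).
\bibitem[Fi2]{Fi2} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).
\bibitem[KZ]{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).
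\bibitem[La]{La} E. Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[MS]{MS} H. Masur and J. Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993).
\bibitem[Mc]{Mc} C. McMullen, \emph{Dynamics of $\mathrm{SL}_2(\R)$ over moduli space in genus two}, Ann. of Math. 165 (2007).
\bibitem[MMW]{MMW} C. McMullen, R. Mukamel and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).
\bibitem[Mi]{Mi} J. Milne, \emph{Jacobian varieties}, in Arithmetic geometry, Springer, 1986.
\bibitem[MW17]{MW17} M. Mirzakhani and A. Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. 209 (2017).
\bibitem[MW18]{MW18} M. Mirzakhani and A. Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. 167 (2018).
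\bibitem[M\"o]{Mo} M. M\"oller, \emph{Linear manifolds in the moduli space of one-forms}, Duke Math. J. 144 (2008).
\bibitem[NW]{NW} D.-M. Nguyen and A. Wright, \emph{Non-Veech surfaces in $\mathcal H^{\rm hyp}(4)$ are generic}, Geom. Funct. Anal. 24 (2014).
\bibitem[SY]{SY} P. Saldin and R. Yang, \emph{Rank 2 affine invariant subvarieties in $\mathcal H(6)$}, arXiv:2608.02855.
\bibitem[Wr14]{Wr14} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).
\bibitem[Wr15]{Wr15} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).
\bibitem[Ya]{Ya} R. Yang, \emph{Rank and rel in strata of Abelian differentials}, arXiv:2611.25118.
\end{thebibliography}

\end{document}
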